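\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\Go}{\mathrm{Go}}
\newcommand{\Stop}{\mathrm{Stop}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{A homogeneous conservative particle system with superpolynomial rate of ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In every dimension $d\ge3$ we construct a translation invariant, finite range system of conserved integer charges with bounded positive rates which relaxes to equilibrium at a stretched exponential rate. This holds for a family of invariant measures of all densities in $[0,1]$, and it survives every weak local perturbation that conserves the charge. The measures are hyperuniform and carry no current under a bias. The same construction gives a three-dimensional quantum memory, protected against arbitrary weak local noise by a time-independent, translation invariant local Lindbladian.
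\end{abstract}

\section{Introduction}

The subject of this paper is a conservative particle system on $\Z^d$, $d\ge3$, which approaches equilibrium faster than any power of time. Each site carries an integer charge and a spin with finitely many values. The dynamics is translation invariant, has finite range and bounded rates, and conserves the charge. Any weak local conservative noise may be added to it, for instance one in which a unit of charge crosses any bond, and any spin takes any value, at a strictly positive rate. For every density $\rho\in[0,1]$ there is then an invariant measure $\mu_\rho$ such that
\[
\Var_{\mu_\rho}(P_tf)\le C_f\,e^{-ct^\gamma}
\]
for all bounded local $f$ (Theorem \ref{thm:main}). Under $\mu_\rho$ the variance of the charge in a cube is at most of surface order, and no macroscopic current flows, however biased the noise is (Corollary \ref{cor:ins}).

A conservation law is expected to forbid such behaviour. Diffusive decay of the variance has been established for Kawasaki dynamics \cite{BZ}, zero range processes \cite{JLQY}, Ginzburg--Landau processes \cite{LY} and, recently, non-gradient exclusion processes \cite{GY}. Without detailed balance, conservative noise is predicted to produce power laws generically, in space as well as in time \cite{GLMS,GLS}. Density fluctuations can be suppressed by special noise, such as noise that conserves the centre of mass \cite{HL}.

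Brze\'zniak, Flandoli, Neklyudov and Zegarli\'nski \cite{BFNZ} challenged this principle with an exponentially ergodic system on the half-line. Their rates grow geometrically and the energy escapes to infinity, so the conservation law is formal. This leaves the question open for the systems the principle is meant for: homogeneous ones with bounded rates and nondegenerate noise. We show that it fails there too, and that the failure is stable.

The system treats displaced charges as errors and corrects them. For this reason it also answers a question from quantum information. Memories protected by engineered dissipation were proposed in \cite{PCC}. A translation invariant one in discrete time is constructed in \cite{DST}, where a continuous time version is outlined. According to \cite{DOA}, apart from the case of thermal noise, no rigorous example with a time-independent, translation invariant local Lindbladian was known in any dimension. Theorem \ref{thm:q} provides one.

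Several ideas are borrowed. The eroding min--max rules and the use of backward paths with linear functionals of sum zero are due to Toom \cite{To}. Hierarchies of majority votes and sparse sets of faults come from \cite{Ts,Ga,BG}, and the protection of data by repetition in two directions from \cite{GR}. Local decoders for point defects were developed in \cite{Ha,BDL,La,SBL}; in particular, attraction to the nearest defect is used in \cite{La}, and motion towards a corner of the cluster in \cite{BH,SBL}. Those decoders rely on noiseless classical processors or on a hardwired synchronous circuit. Here every variable is noisy, and there is neither a clock nor any hardwiring.

\section{The system}\label{sec:sys}

Fix $d\ge3$. Distances and lengths in space and in space-time are measured in the maximum norm $|\cdot|$, and balls are closed. Charges lie in a group $\mathbb G$ and move in the first $d'$ directions. We take $\mathbb G=\Z$ and $d'=d$, except in Section \ref{sec:q}, where $\mathbb G=\Z_2$ and $d'=2$. Sections \ref{sec:sys}--\ref{sec:conf} cover both cases. A \emph{sheet} is a coset of $\Z^{d'}\times\{0\}$, and
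\[
\|u\|=\max_{i\le d'}|u_i|,\qquad h(u)=u_1+\dots+u_{d'}.
\]

A configuration is $\omega=(\eta_x,\sigma_x)_{x\in\Z^d}$, with $\eta_x\in\mathbb G$ and $\sigma_x$ in a finite set $S$. A \emph{conservative map of range $R$ at $x$} reads and changes only sites within distance $R$ of $x$, and preserves their total charge in each sheet. Consider the generator
\begin{equation}\label{gen}
\mathcal Lf(\omega)=\frac{3M}2\sum_x\big[f(\Phi_x\omega)-f(\omega)\big]+\varepsilon\sum_x\E\big[f(\Psi_x\omega)-f(\omega)\big].
\end{equation}
The $\Phi_x$ are the translates of one conservative map, defined below. Its range $R_0$ depends only on $d$, and $M$ is a large integer. The \emph{noise} $\Psi_x$ is an arbitrary random conservative map of range $R\ge R_0$ at $x$ which changes each charge by at most $R$. Its law may depend on $x$. We use the graphical construction: each site has a Poisson \emph{main clock} of rate $3M/2$ and a Poisson \emph{noise clock} of rate $\varepsilon$, and the corresponding map is applied at each ring. The semigroup is denoted by $P_t$.

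\begin{remark}
The basic example of noise moves one unit of charge from $x$ to $x\pm e_i$ at rate $\varepsilon_{\pm i}>0$, and resets $\sigma_x$ to each element of $S$ at a positive rate. Then \eqref{gen} is translation invariant, and any two configurations that differ in a finite set and have the same charge there communicate. Unequal $\varepsilon_i,\varepsilon_{-i}$ describe an external field.
\end{remark}

Under $\Phi$, a charge moves towards the nearest other charges. It learns where they are from a hierarchy of alarms. We first describe an inhomogeneous rule, and then make it translation invariant. Put
\[
\kappa=2^7,\quad B=2^{26},\quad m=13d,\quad N=6mB^2,\quad L_k=WB^k,\quad T_k=NB^k,
\]
where $W\ge3BN$ is a fixed power of two. Thus
\begin{equation}\label{scales}
16\kappa^3T_k=\tfrac12T_{k+1},\qquad 3T_{k+1}\le L_k .
\end{equation}
The \emph{background} is $\beta_x=\lfloor\rho(x_1+1)\rfloor-\lfloor\rho x_1\rfloor\in\{0,1\}$, and the \emph{excess} is $\xi_x=\eta_x-\beta_x$. A site is \emph{charged} if $\xi_x\ne0$.

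\paragraph{Relays.}
A relay consists of a bit and a counter in $\{0,\dots,5M-1\}$. It has a \emph{target}, which is a Boolean function of the nearby configuration. When the main clock of its site rings, the counter is set to $0$ if the bit equals the target, and increases by one otherwise. If it reaches $5M$, the bit is flipped and the counter returns to $0$.

\paragraph{Nodes and wires.}
An integer has \emph{level} $k\ge0$ if it is an odd multiple of $L_k$. Let $\cN_k$ be the set of sites, called \emph{nodes}, whose first two coordinates have level $k$. Let $\cU_k=L_k\big((2\Z+1)^2\times\Z^{d-2}\big)$. For $p\in\cN_{k+1}$ we have $p+\cU_k\subset\cN_k$, and every point of $\R^d$ is within $L_k$ of $p+\cU_k$. For $p\in\cN_k$, let $p^+\in\cN_{k+1}$ be obtained by rounding $p_1,p_2$ to the nearest integers of level $k+1$.

A \emph{wire of order $k$} leads from a node $p'$ to a node $p$, one in $\cN_k$ and the other in $\cN_{k+1}$, where $p-p'=L_kw$, $w\in\Z^d$, $|w|\le3mB^2$. It has $n$ stages, where
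\[
n=T_k\ \ (\text{fast}),\qquad n=4\kappa T_k\ \ (\text{medium}),\qquad\text{or}\quad n=16\kappa^2T_k\ \ (\text{slow}).
\]
Its route $p^0=p',p^1,\dots,p^n=p$ consists of $|w_1|$ legs parallel to $e_1$ followed by $|w_2|$ legs parallel to $e_2$. Each leg has $B^k$ steps of length $W$. In the last leg, each step also includes the shift $W(0,0,w_3,\dots,w_d)$ and is followed by $nB^{-k}-|w_1|-|w_2|$ steps of length zero.

A wire is always present together with its translates along $e_3$. At $y\in p^j+\Z e_3$, $j\ge1$, there are relays $U_0,\dots,U_{13},Y_j$ with the targets
\begin{equation}\label{stage}
U_0:\ Y_{j-1}(y'-e_3)\vee Y_{j-1}(y'+e_3),\qquad U_i:\ U_{i-1},\qquad Y_j:\ U_0\wedge U_{13},
\end{equation}
where $y'=y-p^j+p^{j-1}$. The \emph{input} $Y_0$ is a relay of the source node, and the \emph{output} is $Y_n(p)$.

\paragraph{Alarms.}
Each $p\in\cN_k$ has a relay $A_k(p)$. The target of $A_0(p)$ is $1$ if and only if some site within $4L_0$ of $p$ is charged. A node $p\in\cN_{k+1}$ receives a fast, a medium and a slow wire from $A_k(p+u)$ for each $u\in\cU_k$ with $|u|\le4L_{k+1}$. For each of the three speeds take the disjunction of the outputs. The target of $A_{k+1}(p)$ is the majority of these three values.

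\paragraph{Commands.}
Each $p\in\cN_k$, $k\ge1$, has relays $G^i_k(p)$, $1\le i\le d'$, with the targets
\begin{equation}\label{cmd}
\Go^i\vee(\neg\Stop\wedge\mathrm{Up}^i).
\end{equation}
Here, with $u$ ranging over $\cU_{k-1}$,
\begin{itemize}
\item $\Stop$ is the disjunction of the outputs of fast wires from $A_{k-1}(p+u)$, where $\|u\|\ge mL_k$ and $|u|\le2mL_{k+1}$;
\item $\Go^i$ is the disjunction of the outputs of medium wires from $A_{k-1}(p+u)$, where $u_i\ge10L_k$ and $|u|\le3mL_{k+1}$;
\item $\mathrm{Up}^i$ is the output of a fast wire from $G^i_{k+1}(p^+)$.
\end{itemize}

\paragraph{Motion.}
Each site $x$ has a timer in $\{0,\dots,5M-1\}$ and a direction $e\in\{0,e_1,\dots,e_{d'}\}$. If $x$ is not charged when its main clock rings, both are set to $0$. If it is charged, the timer increases by one. When the timer passes from $0$ to $1$, the site makes a \emph{decision} as follows.
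\begin{itemize}
\item Call a charged site $y$ \emph{visible} if $|y-x|\le2mL_1$ and $\|y-x\|>0$. If there are visible sites, put $e=e_i$ for the least $i\le d'$ such that one of them has $y_i>x_i$.
\item If there are none, put $e=e_i$ for the least $i$ with $G^i_1(p)=1$. Here $p\in\cN_1$ is obtained by rounding $x_1,x_2$ to the nearest integers of level $1$, upwards in case of a tie.
\end{itemize}
In either case $e=0$ if there is no such $i$. When the timer reaches $5M$, the decision is \emph{executed}: the whole excess of $x$ is transferred to the \emph{destination} $x+e$, and the timers and directions of $x$ and $x+e$ are set to $0$. An execution with $e\ne0$ is a \emph{jump}.

\begin{lemma}\label{lem:pattern}
This rule can be realized with a bounded number of relays per site, in such a way that it depends on the position only through the nearby values of finitely many $\{0,1\}$-valued functions of the form $g(\ell_1x_1+\ell_2x_2)$, $\ell\in\Z^2\setminus\{0\}$.
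\end{lemma}

\begin{proof}
We include $\beta$ and, for each of $x_1,x_2$, the following data: its residue modulo $2L_1$; whether it has a level; and, if so, whether the level is $0$, and its odd part modulo $2B$. Let $v$ be the $2$-adic valuation and $\chi(a)$ the parity of $v(a)$, with $\chi(0)=0$. For $a\ne0$,
\begin{equation}\label{test}
v(a')>v(a)\iff\chi(a+ja')\text{ is the same for }j=0,1,2,3.
\end{equation}
Indeed, if $v(a')>v(a)$, all four valuations equal $v(a)$. Otherwise both $v(a')$ and $v(a')+1$ occur among them. We apply \eqref{test} to $2^ix_1$ and $2^{i'}x_2$, in both orders, for $0\le i,i'\le27$. So finitely many further functions tell a site, one of whose coordinates $x_1,x_2$ has a level, the value of $v(x_1)-v(x_2)$ truncated to $[-27,27]$. In particular nodes are recognized, and a node $p\in\cN_k$ knows $(p^+-p)/L_k$.

The \emph{type} of a wire is its role in the rule together with $w$ and its speed. There are finitely many types. The first part of a route lies where $x_2$ has the level of the source, and the second where $x_1$ has the level of the end node. Give each site one set of relays \eqref{stage} for each type, each leg number, and each stage that the leg may place at one site. A site, a type and a leg number determine the wire, so no relay is shared.

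To find the preceding stage, one needs to know only whether a leg ends at the preceding site and, at the beginning or the corner of the route, whether the two coordinates there have the appropriate levels. Since $B=2^{26}$, the data above decide this. If the levels are not appropriate, the stage reads the constant $0$. Relays not in use have target $0$.

Besides the required wires this produces \emph{fragments}, that is, parts of routes which start from the constant $0$ or lead to no node. They do not affect the required wires.
\end{proof}

\paragraph{The pattern.}
Finally, we store each function $g(\ell_1x_1+\ell_2x_2)$ in a \emph{pattern relay} $\zeta(x)$ with the target
\begin{equation}\label{pat}
\bigwedge_{s=\pm1}\ \bigvee_{s'=\pm1}\zeta(x+s\ell^\perp+s'e_3),\qquad \ell^\perp=(-\ell_2,\ell_1,0,\dots,0),
\end{equation}
and let the rule use the stored bits in place of the true values. This defines $\Phi_x$. The spin $\sigma_x$ consists of the relays, the timer and the direction at $x$. The maps $\Phi_x$ are translates of each other and do not depend on $\rho$.

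The \emph{reference configuration} $\omega^*$ has $\eta=\beta$, the true pattern bits, and all other variables equal to $0$. It is fixed by every $\Phi_x$. From now on $\xi$ and the word ``charged'' always refer to the true background.

\section{Sparsity of faults}

Call $(x,j)\in\Z^{d+1}$ a \emph{fault} if, during $[j,j+1)$, the noise clock of $x$ rings, or its main clock rings fewer than $M$ or more than $2M$ times. Faults are independent. Their probability tends to $0$ as $M\to\infty$ and $\varepsilon\to0$.

For a ball $I\subset\R^{d+1}$ of radius $r_I$, let $aI$ be the concentric ball of radius $ar_I$. The length of a polygonal path $\pi$ is denoted by $|\pi|$.

\begin{definition}
A family of balls of radii at least $1$, called \emph{islands}, is \emph{$K$-sparse} if the following holds. Whenever $I,J_1,\dots,J_n$ are distinct islands with $r_{J_i}\le r_I$, and a path $\pi$ meets all of $KI,KJ_1,\dots,KJ_n$, we have
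\begin{equation}\label{sparse}
\sum_i r_{J_i}\le\frac{|\pi|+r_I}{K}.
\end{equation}
We order islands by radius, breaking ties arbitrarily, and write $J\prec I$.
\end{definition}

If each island is dilated by its own factor in $[1,a]$, the new family is $K/a$-sparse. To see this, apply \eqref{sparse} with the originally largest of the balls concerned in the role of $I$. The sum of the new radii of all the balls but one is smallest when the one omitted is the new largest.

\begin{lemma}\label{lem:cover}
For every integer $K\ge8$ there are $\delta,\gamma,c,C>0$ with the following property. If faults have probability at most $\delta$, then almost surely they are covered by a locally finite $K$-sparse family. Moreover, for every point $q$, the component of $\bigcup\frac K8I$ containing $q$, if any, has diameter at least $n$ with probability at most $Ce^{-cn^\gamma}$.
\end{lemma}

\begin{proof}
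\textbf{Step 1} (bad points). Let $\Theta=160K$. Faults are $0$-bad. A point $z\in\Z^{d+1}$ is $j$-bad, $j\geq 1$, if for some $1\le s\le(j+1)/2$ there are $2^s$ points within $\Theta^j$ of $z$ which are $(j-s)$-bad and have mutual distances greater than $4\Theta^{j-s}$. This event depends only on the faults within $2\Theta^j$ of $z$. With $a=(3\Theta)^{d+1}$, the supremum $p_j$ of its probability over $z$ therefore satisfies $p_j\le\sum_s(a^jp_{j-s})^{2^s}$. We claim that
\begin{equation}\label{pj}
p_j\le a^{-4(j+1)}e^{-2^j}.
\end{equation}
For $j\le2$ this holds if $\delta$ is small. For $j\ge3$ induction gives
\[
e^{2^j}p_j\le a^{-6j}+\sum_{s\ge2}a^{-(j+2)2^s}\le a^{-4(j+1)}.
\]
For each $j$ choose greedily a maximal set of $j$-bad points with mutual distances greater than $4\Theta^j$. Put a ball of radius $10\Theta^j$, said to have \emph{rank} $j$, around each of them. By \eqref{pj} these balls are almost surely locally finite. The islands are those not contained in a ball of higher rank. They cover the faults.

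\textbf{Step 2} (sparsity). Let $1\le s\le j+1$. A path of length at most $\Theta^{j+s}$ meets $KJ$ for fewer than $2^s$ islands $J$ of rank $j$. Otherwise their centres would lie within $\Theta^{j+s}$ of a lattice point. That point would be $(j+s)$-bad, and a ball of rank $j+s$ would contain these islands.

Now let $\pi$ be any path. If $|\pi|\le\Theta^{j+1}$, at most one of $I,J_1,\dots,J_n$ has rank $j$. Such ranks contribute at most $2r_I/\Theta$ to the left side of \eqref{sparse}. For any other $j$, define $l\ge1$ by $\Theta^{j+l}<|\pi|\le\Theta^{j+l+1}$, put $s=\min(l,j+1)$, and cut $\pi$ into pieces of length at most $\Theta^{j+s}$. Rank $j$ contributes at most $20|\pi|(2/\Theta)^s$. Each $s$ arises for at most two values of $j$, so these contributions add up to at most $160|\pi|/\Theta$. This proves \eqref{sparse}.

\textbf{Step 3} (components). Take a chain of distinct, consecutively intersecting balls $\frac K8J$, the first of which contains $q$. Let $\Sigma$ be the sum and $r$ the maximum of the $r_J$. The path through their centres has length at most $K\Sigma/4$, so \eqref{sparse} gives $\Sigma\le2r$. Hence the chain lies within $Kr/2$ of $q$. A component of diameter at least $n$ thus requires an island $I$ with $r_I\ge n/K$ and $q\in KI$. Summing \eqref{pj} gives the claim, with $\gamma=\log2/\log\Theta$.
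\end{proof}

The next lemma is a deterministic form of Toom's stability argument.

\begin{lemma}\label{lem:erode}
Let $H\ge1$ and $\lambda_0=11H^2$, and consider a finite $K$-sparse family with $K\ge30\lambda_0H^3$. Let $X$ be a finite set whose elements have positions in space-time. Let $\phi:X\to\R$ satisfy $|\phi(p)-\phi(q)|\le H(|p-q|+1)$. Suppose that each $q\in X$ outside the islands has two parents $q_\pm\in X$, within distance $H$ of $q$ and earlier by at least $1$, such that
\[
\pm\big(\phi(q_\pm)-\phi(q)\big)\ge1 .
\]
Then $X\subset\bigcup\lambda_0I$.
\end{lemma}

\begin{proof}
If $q$ lies in an island, let $I(q)$ be the largest one containing it. Otherwise let $I(q)$ be the larger of $I(q_+)$ and $I(q_-)$. We show by induction on time that $p\in\lambda_0I(p)$.

Put $I=I(p)$. Starting at $p$, go from $q$ to $q_+$ if $I(q_+)=I$. Otherwise make a \emph{forced} step to $q_-$. After $n_+$ steps this path ends at a point $z_+\in I$. At a forced step, $q_+\in\lambda_0J$ for some $J\prec I$, so $q\in2\lambda_0J$. Since time decreases, a given $J$ accounts for at most $5\lambda_0r_J$ forced steps. By \eqref{sparse} there are at most $5\lambda_0(Hn_++r_I)/K$ of them. Each changes $\phi$ by at most $2H^2$, so
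\[
\phi(z_+)-\phi(p)\ge n_+-15\lambda_0H^2(Hn_++r_I)/K\ge n_+/2-r_I .
\]
Exchanging the signs gives $z_-\in I$ with $\phi(p)-\phi(z_-)\ge n_-/2-r_I$. As $\phi(z_+)-\phi(z_-)\le3Hr_I$, we get $n_+\le10Hr_I$. Therefore $p\in11H^2I$.
\end{proof}

\section{Reliability of signals}\label{sec:sig}

This section and the next are deterministic. The process starts from $\omega^*$, and arbitrary conservative maps of range $R$ are applied at the noise rings. Until Proposition \ref{prop:conf} we assume that there are finitely many faults, covered by a finite $K$-sparse family. The state at time $t$ means the state just before any ring at $t$. No constant depends on $M$, and $K$ is taken large in terms of all the other constants.

Suppose that there is no fault within $R+10$ of $(x,t)$. Then:
\begin{equation}\label{relay}
\begin{gathered}
\text{if a relay at $x$ has value $b$ at time $t$,}\\
\text{its target had value $b$ at some time in $[t-7,t-1]$.}
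\end{gathered}
\end{equation}
Otherwise the at least $5M$ rings in $[t-7,t-1]$ would leave it with value $1-b$ and counter $0$, and the at most $4M$ later rings could not flip it.

Let $H$ be large enough, depending on $d$, for all applications of Lemma \ref{lem:erode} below. Put
\[
\lambda_1=1500d,\qquad\lambda=2\lambda_0+30mL_1\lambda_1,\qquad\alpha=\frac1{20\lambda^2B},\qquad\Lambda=\frac{5mL_2}{\alpha}.
\]

We first dispose of the pattern. Dilate the islands so that the ball of radius $2R+200$ around each fault is interior to a single island. The true pattern is constant along $\ell^\perp$ and $e_3$. By \eqref{pat} and \eqref{relay}, a wrong $1$ outside the islands has two wrong parents as in Lemma \ref{lem:erode}, with $\phi=\ell^\perp\cdot x$. A wrong $0$ has two, with $\phi=x_3$. Applying the lemma to the ancestors of a wrong bit, we find that all wrong bits lie in $\bigcup\lambda_0I$.

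Call a point \emph{clean} if there is no fault and no wrong pattern bit within $2R+200$ of it. After one more dilation, \emph{every point not interior to an island is clean}. We use the words ``island'' and ``$K$-sparse'' for this dilated family from now on.

Let $\Xi\subset\R^{d+1}$ be the union of the closed vertical segments along which a site is charged, and of the horizontal segments joining the origin and destination of each jump. A \emph{worldline} is a path through clean points of $\Xi$ which runs down vertical segments and crosses horizontal ones from destination to origin. At clean points a site becomes charged only by receiving a jump. So every point of $\Xi$ lies in an island or is joined to one by a worldline. We need two further facts.
\begin{itemize}
\item[(M1)] A worldline of duration $u$ contains at most $u+1$ jumps.
\item[(M2)] Let $(x,t)$ be a clean point of a vertical segment. Then a decision with destination $x$ was made at a charged point $(x',t')$ with $1\le t-t'\le14$.
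\end{itemize}
Indeed, an arrival resets the timer, and an execution follows its decision after a time between $1$ and $7$. This gives (M1). For (M2), either a jump arrived at $x$ during $[t-7,t]$, or $x$ was charged throughout this period and so executed a decision to stay.

For the rest of this section fix a subfamily $\cJ$ of the islands. The balls $\lambda J$, $J\in\cJ$, are called \emph{halos}, and their union is $D$. A \emph{trace} is a path made of finitely many worldlines and straight segments, each of these segments lying in one halo.

\begin{lemma}\label{lem:speed}
Let a trace lead from $p$ to $q$, and let $\Delta$ be the time of $p$ minus the time of $q$. If it uses only halos with $r_J\le\varrho$, then
\[
|p-q|\le2\Delta_++20\lambda\varrho+2,\qquad\Delta_+=\max(\Delta,0).
\]
The same holds with $\varrho=r_I/K$ if it ends in an island $I$ and uses only halos with $J\prec I$.
\end{lemma}

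\begin{proof}
Halos are convex, so we may shorten the trace $\pi$ until each is used at most once. Let $\Sigma$ be the sum of the $r_J$ used. There are at most $\Sigma+1$ worldlines, of total duration at most $\Delta+2\lambda\Sigma$. By (M1),
\[
|p-q|\le\Delta_++5\lambda\Sigma+1,\qquad|\pi|\le2\Delta_++7\lambda\Sigma+1 .
\]
In both cases \eqref{sparse} gives $\Sigma\le2\varrho+|\pi|/K$. Hence $\Sigma\le4\varrho+(4\Delta_++2)/K$, and the result follows.
\end{proof}

Call a space-time set \emph{$k$-good} if it meets no island outside $\cJ$ and no halo with $r_J>\alpha B^k$. A $0$-good set meets no halo at all. Points of a good set outside $D$ are clean. Note that $20\lambda\alpha B^k+2<T_k$. Applying Lemma \ref{lem:speed} up to the first visit to the boundary, we obtain:
\begin{equation}\label{slow}
\begin{gathered}
\text{if the box $\{|y-x|\le3T_k,\ |s-t|\le T_k\}$ is $k$-good,}\\
\text{a trace from $(x,t)$ stays in it until it first reaches time $t-T_k$.}
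\end{gathered}
\end{equation}

\begin{lemma}\label{lem:wire}
Consider a wire of order $k$ with $n$ stages from $p'$ to $p$. Suppose that $(p,t)\notin D$, and that the $n$-neighbourhood of the route, over the times $[t-\kappa n,t]$, is $(k+1)$-good. If the output equals $b$ at some time in $[t-7,t-1]$, then the input equals $b$ at a point
\[
(p'+ze_3,s)\notin D,\qquad|z|\le n,\quad n\le t-s\le\kappa n .
\]
\end{lemma}

\begin{proof}
Apply \eqref{relay} to \eqref{stage} at a clean point $(y,s)$ of stage $j\ge1$. If $Y_j=1$, there are two parents with $Y_{j-1}=1$, one with delay in $[2,14]$ and one with delay in $[15,105]$. In this case take $\phi=2s-29j$. If $Y_j=0$, then $Y_{j-1}$ vanishes at both $y'\pm e_3$ with some delay in $[2,105]$. In this case take $\phi=y_3-p^j_3$. The route is monotone and has boundedly many stages per step, so both functions satisfy the hypotheses of Lemma \ref{lem:erode}.

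Let $X$ consist of the output point and its ancestors, where we stop at stage $0$ and in islands. Suppose that the conclusion fails. Then all points of $X$ at stage $0$ lie in $D$. Replace $J\in\cJ$ by $\lambda J$ whenever this halo contains such a point, and apply Lemma \ref{lem:erode} to the resulting family.

The output point cannot lie in $\lambda_0J$ for an unreplaced $J$, because $(p,t)\notin D$. So it lies in $\lambda_0\lambda J$ for a replaced one. It is then within $2\lambda^2\alpha B^{k+1}<n$ of a point of $X$ at stage $0$. But such points are earlier by at least $2n$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:alarm}
Let $p\in\cN_k$ and $(p,t)\notin D$. Suppose that the box
\[
Q_k(p,t)=\{(y,s):|y-p|\le5L_k,\ |s-t|\le T_k\}
\]
is $k$-good.
\begin{itemize}
\item[i)] If $A_k(p)=1$ at time $t$, there is a charged point $(y,s)\in Q_k(p,t)\setminus D$ with $s\le t$.
\item[ii)] If a trace from $(y,t)$ with $|y-p|\le3L_k$ reaches time $t-T_k$, then $A_k(p)=1$ at time $t$.
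\end{itemize}
\end{lemma}

\begin{proof}
For $k=0$ the box meets no halo, so a trace in it is a worldline. Both claims follow from \eqref{relay} and \eqref{slow}.

We pass from $k$ to $k+1$. By \eqref{scales}, Lemma \ref{lem:wire} applies to all wires read by $A_{k+1}(p)$. For a wire with $n$ stages, the box $Q_k$ around the resulting input point lies in $Q_{k+1}(p,t)$ and in the time slab $[t-\kappa n-T_k,\,t-n+T_k]$. The slabs of the three speeds are more than $T_k$ apart.

By \eqref{sparse}, at most one halo meeting $Q_{k+1}(p,t)$ has $r_J>\alpha B^k$. Its diameter is at most $2\lambda\alpha B^{k+1}<T_k$. So for at least two speeds, which we call \emph{sound}, all these boxes $Q_k$ are $k$-good.

If $A_{k+1}(p)=1$, then by \eqref{relay} some wire of a sound speed had output $1$. Lemma \ref{lem:wire} and induction give i).

If $A_{k+1}(p)=0$, then all wires of some sound speed had output $0$. Under the hypothesis of ii), choose among them one whose source is within $L_k$ of $y$. Lemma \ref{lem:wire} gives a point $(p'',s)\notin D$ with $A_k=0$ and $|p''-y|\le2L_k$. By \eqref{slow}, the trace reaches time $s$ within $3T_{k+1}\le L_k$ of $y$, and it goes on to time $s-T_k$. This contradicts ii) for $k$.
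\end{proof}

Call $(x,t)$ \emph{remote} if it lies in no ball $\Lambda J$, $J\in\cJ$. For such a point and $k\ge1$ put
\begin{align*}
V_k&=\{(y,s):|y-x|\le4mL_{k+1},\ |s-t|\le2T_k\},\\
O_k&=\{(p,s)\notin D:\ p\in\cN_k,\ |p-x|\le2L_k,\ 0\le t-s\le2\kappa T_{k-1}\}.
\end{align*}
A halo meeting $V_k$ has $(\Lambda-\lambda)r_J\le4mL_{k+1}$, and hence $r_J\le\alpha B^{k-1}$. In particular $V_1\cap D=\emptyset$.

\begin{lemma}\label{lem:cmd}
Let $(x,t)$ be remote, let $V_k$ meet no island outside $\cJ$, and let $(p,s)\in O_k$. Consider the wires in \eqref{cmd} at a time in $[s-7,s-1]$.
\begin{itemize}
\item[i)] If a wire from $A_{k-1}(p+u)$ has output $1$, there is a charged point $(y,s')\in V_k\setminus D$ with $|y-x-u|\le3L_k$ and $T_{k-1}\le t-s'\le T_k$. If the wire is fast, then $t-s'\le4\kappa T_{k-1}$.
\item[ii)] A wire from $A_{k-1}(p+u)$ with $n$ stages has output $1$ if some trace reaches time $t-T_k$ from a point $(y,s')$ with $|y-p-u|\le L_{k-1}$ and $0\le t-s'\le n$.
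\item[iii)] If $\mathrm{Up}^i=b$, and $V_{k+1}$ meets no island outside $\cJ$, then $G^i_{k+1}=b$ at a point of $O_{k+1}$ with time at most $s-1$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $V_k$ is $(k-1)$-good. For a wire from $A_{k-1}(p+u)$, Lemma \ref{lem:wire} gives an input point outside $D$ with the same value as the output. It is within $L_{k-1}$ of $p+u$, and its time $s''$ satisfies
\[
n\le t-s''\le\kappa n+2\kappa T_{k-1}\le T_k-T_{k-1}.
\]
Its box $Q_{k-1}$ lies in $V_k$, so Lemma \ref{lem:alarm} i) gives i). In ii), the trace reaches time $s''\le s'$ within $L_{k-1}$ of $y$, by \eqref{slow}. Thus the value is $1$ by Lemma \ref{lem:alarm} ii). Part iii) follows from Lemma \ref{lem:wire}, since $2L_k+L_{k+1}+T_k\le2L_{k+1}$ and $2\kappa T_{k-1}+\kappa T_k\le2\kappa T_k$.
\end{proof}

\section{Confinement of charges}\label{sec:conf}

We now show that the charges created in an island recombine in a time proportional to its radius. The reason is that they lie in a simplex $\{x_i\le a_i\ (i\le d'),\ h(x)\ge a_0\}$ whose last face advances at a positive speed, while the others stay almost fixed.

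\begin{lemma}\label{lem:conf}
$\Xi\subset\bigcup\lambda I$.
\end{lemma}

\begin{proof}
For $p\in\Xi$, let $I(p)$ be the largest island $I$ that can be reached from $p$ by a trace using only halos $\lambda J$ with $J\prec I$. We prove that $p\in\frac\lambda2I(p)$ by induction on $I(p)$.

Fix $p$ and put $I=I(p)$, $r=r_I$ and $\cJ=\{J:J\prec I\}$. Measure positions and times from the centre of $I$. Let $E$ be the set of all space-time points from which a trace leads to $I$.

\textbf{Step 1} (isolation). No island larger than $I$ meets $\lambda I$, and no $q\in\Xi\cap\lambda I$ has $I(q)\succ I$. Otherwise the trace from $p$ could be prolonged through $\lambda I$ to a larger island. Together with the induction hypothesis, this gives
\begin{equation}\label{inE}
(\Xi\cap\lambda I)\setminus\bigcup_{J\in\cJ}\tfrac\lambda2J\ \subset\ E .
\end{equation}
By Lemma \ref{lem:speed},
\begin{equation}\label{cone}
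|(x,t)|\le2t_++6r\qquad\text{for }(x,t)\in E .
\end{equation}
So it is enough to show that the time of $p$ is at most $\lambda_1r$.

In Steps 2 and 3, let $(x,t)\in\lambda I$ be a remote charged point at which a decision is made, with $4r\le t\le\lambda_1r$. It is clean, and it belongs to $E$ by \eqref{inE}.

\textbf{Step 2} (a partner). \emph{There is a charged point $(y^*,t)\in E$ with $y^*\ne x$ in the sheet of $x$.}

Take the union of $\Xi$ and all islands, restrict it to times at most $t$, and consider the component of $(x,t)$. The sites whose charges change in a transition are joined by a horizontal segment or lie in one island. So the total excess of this component in each sheet is always zero. Hence it contains another charged point $(y^*,t)$ in the sheet of $x$.

Follow a polygonal path in the component from $(x,t)$ to $(y^*,t)$. Stop at its end or at its first visit to the boundary of $\lambda I$, and call this point $q''$. Let $q'$ be the last point up to $q''$ which is not interior to a halo. Then $q'\in I$ or $q'\in\Xi$, so $q'\in E$ by \eqref{inE}. The path from $q''$ back to $q'$ is a trace, so $q''\in E$. By \eqref{cone}, $q''$ is not on the boundary of $\lambda I$. Thus $q''=(y^*,t)$.

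\textbf{Step 3} (witnesses). \emph{There is a charged point $(y,s)\in E$, called a witness, with $t/2\le s\le t$ and $|y-x|\le4mL_2(t-s+1)$, such that}
\begin{equation}\label{wit}
\begin{aligned}
y_i&\ge x_i+1&&\text{if the decision is }e_i,\\
h(x)-h(y)&\ge\max(1,t-s)&&\text{if the decision is }0 .
\end{aligned}
\end{equation}

If there are visible sites, one of them is a witness with $s=t$. It belongs to $E$ by \eqref{inE}, since $V_1\cap D=\emptyset$.

Otherwise $|y^*-x|=\|y^*-x\|>2mL_1$. Define $k^*\ge1$ by
\[
(m+3)L_{k^*}\le|y^*-x|<(m+3)L_{k^*+1}.
\]
By \eqref{cone}, $L_{k^*}\le7t$, and so $2T_{k^*}\le t/2$. Hence $V_{k^*}$ lies in $\lambda I$ and misses $I$. Lemma \ref{lem:cmd} therefore applies for all $k\le k^*$. The charged points it provides belong to $E$, and their traces, like that of $(y^*,t)$, reach time $t-T_k$ on the way to $I$.

Fix $i\le d'$, and let $b_i$ be the value of $G^i_1$ at the point of $O_1$ read by the decision. Suppose that $G^i_k=b_i$ at a point of $O_k$. By \eqref{relay}, the target \eqref{cmd} was $b_i$ shortly before. If $\Go^i=\Stop=0$ at that moment, Lemma \ref{lem:cmd} iii) lets us pass to level $k+1$. At level $k^*$ we have $\Stop=1$, by Lemma \ref{lem:cmd} ii) applied to $(y^*,t)$; the relevant $u$ satisfies $|u-(y^*-x)|\le3L_{k^*}$. So this ascent ends at a level $k_i\le k^*$ where $\Go^i=1$ or $\Stop=1$.

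Suppose that the decision is $e_i$. Then $b_i=1$, so $\Go^i=1$ at level $k=k_i$. Lemma \ref{lem:cmd} i) gives a witness with $y_i-x_i\ge7L_k$.

Suppose that the decision is $0$. Then all $b_i$ vanish, so $\Go^i=0$ throughout the $i$-th ascent, and $\Stop=1$ at its end. Let $k=\min_ik_i$. Lemma \ref{lem:cmd} i) gives a charged point $(y,s)\in E$ with
\[
\|y-x\|\ge(m-3)L_k,\qquad|y-x|\le2mL_{k+1}+3L_k,\qquad t-s\le4\kappa T_{k-1}.
\]
Assume that $y_i-x_i\ge13L_k$ for some $i\le d'$. The wires of $\Go^i$ have $4\kappa T_{k-1}$ stages, so Lemma \ref{lem:cmd} ii) gives $\Go^i=1$ at level $k$ of the $i$-th ascent. This is a contradiction. Hence $y_i-x_i<13L_k$ for all $i\le d'$, and one of these differences is at most $-(m-3)L_k$. Since $m=13d$, we get $h(x)-h(y)\ge L_k\ge t-s$.

In both cases the bound on $|y-x|$ follows from $(y,s)\in V_k$ and $t-s\ge T_{k-1}$.

\textbf{Step 4} (backward paths). Suppose that the time of $p$ exceeds $\lambda_1r$. Let $q^*\in E$ be the first point of its trace at time $\lambda_1r$. Put $\phi_0=-h$ and $\phi_i(x)=x_i$, so that $\phi_0+\dots+\phi_{d'}=0$.

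For each $\nu\in\{0,\dots,d'\}$ we construct a sequence of points of $E$, starting at $q^*$. Each of them lies in $D$ or on a vertical segment of $\Xi$. We continue as long as the current point $q=(x,t)$ has $t\ge20r$. There are two kinds of steps.

\emph{Regular steps.} Suppose that $q$ lies in no ball $2\Lambda J$, $J\in\cJ$. Take the decision point $(x',t')$ given by (M2). Step 3 applies to it. If $\nu=0$ and the decision is $0$, or if $\nu\ge1$ and the decision is $e_\nu$, go to the witness. Otherwise go to $(x',t')$.

The time drops by some $\Delta\ge1$, and the step has length at most $(4mL_2+1)\Delta$. By \eqref{wit}, $\phi_\nu$ does not decrease if $\nu\ge1$. If $\nu=0$, it increases by at least $\Delta/15$.

\emph{Irregular steps.} Otherwise let $J$ be the largest island of $\cJ$ with $q\in2\Lambda J$. By \eqref{sparse} and \eqref{cone}, $r_J\le(2\lambda_1+7)r/K$, so $11\Lambda r_J\le r$. No halo $\lambda J'$ with $J'\succ J$ comes within $11\Lambda r_J$ of $q$. Indeed, \eqref{sparse} would then give $r_J\le r_{J'}/K$, and so $q\in2\Lambda J'$.

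Follow a trace from $q$ to $I$ until it first reaches time $t-5\Lambda r_J$, and go to that point. By Lemma \ref{lem:speed} the trace stays within $11\Lambda r_J$ of $q$ until then. The new point is earlier than the whole ball $2\Lambda J$, so $J$ is never used again.

\textbf{Step 5} (conclusion). Each sequence ends at a point $z_\nu\in E$ with time in $[2r,20r)$. By \eqref{cone}, $|z_\nu|\le46r$. The polygonal path through the sequence has length at most $(4mL_2+1)\lambda_1r$, and it meets $KI$. By \eqref{sparse}, its irregular steps have total length at most $r$ when $K$ is large. Therefore
\[
\phi_i(z_i)\ge\phi_i(q^*)-r\quad(i\ge1),\qquad
\phi_0(z_0)\ge\phi_0(q^*)+\frac{(\lambda_1-21)r}{15}-dr .
\]
On the other hand $\sum_\nu\phi_\nu(z_\nu)\le92dr$. Summing over $\nu$ gives $(\lambda_1-21)/15\le94d$. This is false for $\lambda_1=1500d$.
\end{proof}

\begin{proposition}\label{prop:conf}
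There are integers $K_0$ and $\Lambda_0\ge2R+2$, depending only on $d$ and $R$, with the following property. Let the process start from $\omega^*$, and let the faults be covered by a $K_0$-sparse family. Then, whatever conservative maps of range $R$ are applied at the noise rings,
\[
\omega_x(t)=\omega^*_x\qquad\text{for all }(x,t)\notin\bigcup\Lambda_0I .
\]
\end{proposition}

\begin{proof}
In the graphical construction $\omega_x(t)$ depends only on the clocks in a bounded set. Outside a larger bounded set, delete the noise rings and replace the main rings of each fault by exactly $M$ rings. So we may assume that there are finitely many faults and islands. We use the dilated family of Section \ref{sec:sig}, and let $\cJ$ consist of all islands. By Lemma \ref{lem:conf}, there is no charged point outside $D$.

At a remote point, $Q_k\subset V_{k+1}$ is $k$-good, so $A_k=0$ by Lemma \ref{lem:alarm} i). Suppose that $G^i_k=1$ at a remote point, which then belongs to its own set $O_k$. By Lemma \ref{lem:cmd} i), $\Go^i=0$, and so $\mathrm{Up}^i=1$. By iii), $G^i_{k+1}=1$ at a point of $O_{k+1}$ earlier by at least $1$. Repeating this, we reach times at which the configuration was $\omega^*$, a contradiction.

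Thus the input of every wire and fragment vanishes outside $\bigcup\Lambda I$. Apply Lemma \ref{lem:erode} to the family $\{\Lambda I\}$, with $\phi=2s-29j$ as in Lemma \ref{lem:wire}. It shows that all $Y_j$ vanish outside $\bigcup\lambda_0\Lambda I$. At a clean point, the relays $U_i$, the counters, the timer and the direction can be nonzero only if some $Y_j$, $A_k$, $G^i_k$ or $\xi$ is nonzero within distance $2R+200$. The result follows.
\end{proof}

\section{Invariant measures}\label{sec:inv}

Let $K=\max(K_0,16\Lambda_0)$. Choose $M$ and $\varepsilon_0>0$ so that Lemma \ref{lem:cover} applies whenever $\varepsilon\le\varepsilon_0$. From now on $c,C,\gamma$ are positive constants depending only on $d$ and $R$.

Let the clocks run for all $t\in\R$. Call the components of $\bigcup2\Lambda_0I$ \emph{clusters}, and let $Z(q)$ be the cluster containing $q$, or the empty set. By Lemma \ref{lem:cover},
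\begin{equation}\label{tail}
\mathbb P\big(\operatorname{diam}Z(q)\ge n\big)\le Ce^{-cn^\gamma}.
\end{equation}
For a space-time set $F$ bounded below in time, let $\omega^F$ be the process which equals $\omega^*$ in the remote past and uses only the noise rings in $F$. We write $\omega^{(s)}$ when $F=\Z^d\times[s,\infty)$.

\begin{proposition}\label{prop:inv}
Almost surely, for all $x$ and $t$, $\omega^{(s)}_x(t)$ is eventually constant as $s\to-\infty$. The limit $\omega(t)$ is a stationary Markov process with generator \eqref{gen}. Its law $\mu_\rho$ at a fixed time satisfies $\sup_x\mu_\rho(|\eta_x|^n)<\infty$ for all $n$. For every cube $\Gamma$ of side $l$,
\begin{equation}\label{dens}
\Big|\mu_\rho\Big(\sum_{x\in\Gamma}\eta_x\Big)-\rho l^d\Big|\le Cl^{d-1}.
\end{equation}
\end{proposition}

\begin{proof}
Proposition \ref{prop:conf} applies to every $\omega^F$, with the same islands. A transition that changes anything does so at a point of some $\Lambda_0I$. All the sites it reads or writes then lie in $2\Lambda_0I$, and so in one cluster. By induction over the finitely many rings in a cluster $Z$,
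\begin{equation}\label{loc}
\omega^F=\omega^{F'}\text{ on }Z\qquad\text{whenever }F\cap Z=F'\cap Z .
\end{equation}
Outside the clusters every $\omega^F$ equals $\omega^*$. So the limit exists. Its definition commutes with time shifts, it follows the graphical construction, and $\omega(t)$ depends only on the past rings. This gives stationarity and the Markov property.

Each ring in $Z$ increases the sum of $|\xi_x|$ over the time section of $Z$ by at most a constant. With \eqref{tail}, this bounds all moments of $\xi_x(t)$, uniformly in $x$, $t$ and $F$.

The sum of $\xi_x(t)$ over each time section of a cluster is zero. Hence only those $x\in\Gamma$ whose cluster contains a site outside $\Gamma$ contribute to $\sum_\Gamma\xi_x(0)$. By \eqref{tail} and the Cauchy--Schwarz inequality, the mean of this sum is at most
\[
\sum_{x\in\Gamma}Ce^{-c\operatorname{dist}(x,\Gamma^c)^\gamma}\le Cl^{d-1}
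\]
in absolute value. Since $|\sum_\Gamma\beta_x-\rho l^d|\le l^{d-1}$, we obtain \eqref{dens}.
\end{proof}

\section{Ergodicity}

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $R\ge R_0$, and let $M$ and $\varepsilon_0$ be as above. For every noise of range $R$ in \eqref{gen}, every $\varepsilon\le\varepsilon_0$ and every $\rho\in[0,1]$, the invariant measure $\mu_\rho$ has density $\rho$. For every bounded function $f$ depending on $n$ sites and all $t\ge0$,
\begin{align*}
\mu_\rho\big[(P_tf-\mu_\rho f)^2\big]&\le Cn\|f\|_\infty^2\,e^{-ct^\gamma},\\
|P_tf(\omega^*)-\mu_\rho f|&\le Cn\|f\|_\infty\,e^{-ct^\gamma}.
\end{align*}
\end{theorem}

\begin{proof}
The density is given by \eqref{dens}. By \eqref{loc}, $\omega_x(t)=\omega^{(0)}_x(t)$ unless $Z(x,t)$ has diameter at least $t$. So, by \eqref{tail},
\[
\mathbb P\big(f(\omega(t))\ne f(\omega^{(0)}(t))\big)\le Cne^{-ct^\gamma}.
\]
This gives the second inequality. The process $\omega^{(0)}$ is independent of $\omega(0)$. Therefore
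\[
P_tf(\omega(0))-P_tf(\omega^*)=\E\big[f(\omega(t))-f(\omega^{(0)}(t))\,\big|\,\omega(0)\big],
\]
and the first inequality follows from Jensen's inequality.
\end{proof}

The \emph{displacement} of a transition $\eta\to\eta'$ in a given direction $i$ is $\sum_yy_i(\eta'_y-\eta_y)$. Let $\mathsf J(\Gamma,t)$ be the total displacement caused by the clocks of $\Gamma$ during $[0,t)$, that is, the integrated current.

\begin{corollary}\label{cor:ins}
In the stationary process, for every cube $\Gamma$ of side $l$ and every integer $t\ge1$,
\begin{gather*}
|\Cov(\eta_x,\eta_y)|\le Ce^{-c|x-y|^\gamma},\qquad\Var\Big(\sum_{x\in\Gamma}\eta_x\Big)\le Cl^{d-1},\\
|\E\,\mathsf J(\Gamma,t)|+\Var\mathsf J(\Gamma,t)\le C(l^{d-1}t+l^d).
\end{gather*}
In particular, the mean and the variance of the current per unit volume and time vanish as $l,t\to\infty$.
\end{corollary}

\begin{proof}
Let $(X_z)$ be either the family $\xi_x(0)$, indexed by $\Z^d$, or the family of the displacements caused by the clocks of $x$ during $[j,j+1)$, indexed by $(x,j)\in\Z^{d+1}$. Let $X^F_z$ be the same variables for $\omega^F$. All of them have uniformly bounded fourth moments.

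By \eqref{tail} and \eqref{loc}, deleting the noise rings more than $n$ time units before $z$ changes $X_z$ or $X^F_z$ with probability at most $Ce^{-cn^\gamma}$. In time $n$, influence in the graphical construction travels further than $Cn$ only with exponentially small probability. So each variable is within $Ce^{-cn^\gamma}$, in $L^2$, of a function of the rings and noise maps within $Cn$ of $z$. Hence
\[
|\Cov(X_z,X_{z'})|+|\Cov(X^F_z,X^F_{z'})|\le Ce^{-c|z-z'|^\gamma}.
\]

The $X_z$ sum to zero over each cluster. For the displacements this holds because the dipole moment of the excess in a cluster starts and ends at zero. For bounded $F$ we thus have $\sum_{z'}X^F_{z'}=0$, and the series converges in $L^2$ by \eqref{tail} and \eqref{loc}. Taking the covariance with $X^F_z$ and letting $F$ increase to the whole space-time gives $\sum_{z'}\Cov(X_z,X_{z'})=0$. So for a box $\Pi$ of indices,
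\[
\Var\sum_{z\in\Pi}X_z=-\sum_{z\in\Pi,\ z'\notin\Pi}\Cov(X_z,X_{z'})\le C|\partial\Pi| .
\]
The mean of $\mathsf J$ is bounded as in the proof of \eqref{dens}.
\end{proof}

\begin{remark}
The measures $\mu_\rho$ break the translation symmetry of the generator, because they remember the pattern. Compare \cite{KSR}, where it is argued that a gap with a unique steady state requires integer density.
\end{remark}

\begin{remark}
As in Ginzburg--Landau models, the conserved variable is unbounded. The proof uses this when two excesses merge, and it does not cover bounded occupation numbers. The exponent $\gamma$ is very small. We do not know whether $\gamma=1$ is possible with positive rates, and the construction does not cover $d\le2$.
\end{remark}

\section{Quantum memory}\label{sec:q}

Let $L\ge L_3$ be a power of two. Place a toric code in each plane $x_3=\mathrm{const}$ of the torus $(\Z/L\Z)^3$. Each site $x$ carries the qubits of the edges $\{x,x+e_1\}$ and $\{x,x+e_2\}$, and it labels one star and one plaquette operator. Together the codes store $2L$ logical qubits.

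The eigenvalues of the stars and of the plaquettes define two configurations of $\Z_2$ charges, the \emph{syndromes}. We use three elementary properties. A Pauli operator preserves the total charge of each kind in each plane. A charge is moved across a bond by a one-qubit Pauli operator, which does not affect the charges of the other kind. A Pauli operator that changes no syndrome and is supported in a box of side less than $L/2$ acts on the code space as a scalar.

Take $d=3$, $d'=2$, $\mathbb G=\Z_2$ and $\rho=0$. Give each site two registers $\mathbb C^S$, one for each kind of charge. Let $\mathcal C_x$ be the channel which measures the syndromes and registers within distance $R_0$ of $x$, applies $\Phi_x$ for each kind, and forgets the outcome. Let $\mathcal T_x$ be the channel which completely depolarizes the sites within distance $R$ of $x$. Define
\[
\mathcal L_1=\frac{3M}2\sum_x(\mathcal C_x-\mathrm{id})+\varepsilon\sum_x(\mathcal T_x-\mathrm{id}).
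\]
This Lindbladian is local, time-independent and translation invariant. Let $\mathcal D$ be the decoder which applies all the $\mathcal C_x$ in a fixed order, repeats this sweep $ML$ times, and discards the registers.

\begin{theorem}\label{thm:q}
For every $R\ge R_0$ there are $M$ and $\varepsilon,\varepsilon',\gamma,c,C>0$, independent of $L$, and for each $L$ a product state $\sigma^*$ of the registers, with the following property. Let $\mathcal K=\sum_x\mathcal K_x$, where $\mathcal K_x$ is any Lindbladian of diamond norm at most $\varepsilon'$ acting on the qubits and registers within distance $R$ of $x$. Then for every code state $\psi$ and all $t\ge0$,
\[
\big\|\mathcal D\,e^{t(\mathcal L_1+\mathcal K)}(\psi\otimes\sigma^*)-\psi\big\|_1\le C(1+t)\,e^{-cL^\gamma}.
\]
\end{theorem}

\begin{proof}
\textbf{Step 1} (a periodic pattern). Let $n$ be the largest integer with $L_{n+2}\le L$. In Lemma \ref{lem:pattern}, declare that no integer has a level above $n$, and set $\chi=0$ on multiples of $L$. The pattern becomes $L$-periodic, and we let $\sigma^*$ be the corresponding reference state of the registers. The tests \eqref{test} in use are unaffected, since their proof involves only valuations up to $v(L_n)+28$. At level $n$, $\mathrm{Up}^i$ is now the output of a fragment fed by $0$. By the proof of Lemma \ref{lem:wire}, it vanishes under the hypotheses of that lemma.

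The existence of a level was needed only in Step 3 of Lemma \ref{lem:conf}, where $L_{k^*}\le7\lambda_1r$. So Proposition \ref{prop:conf} remains true provided that all radii are at most $c_0L$, for a small constant $c_0$. We use it with $R+1$ in place of $R$, and take $K$ as in Section \ref{sec:inv}. We may assume that $c_0\le1/(64K)$.

\textbf{Step 2} (Poisson clocks). The Choi matrix of $\mathcal T_x$, on the sites where it acts, is positive definite. Hence $\mathcal E_x=\mathcal T_x+\mathcal K_x/\varepsilon$ is a channel if $\varepsilon'/\varepsilon$ is small. Thus $e^{t(\mathcal L_1+\mathcal K)}$ is the average of the compositions of the $\mathcal C_x$ and $\mathcal E_x$, applied at the rings of the main and noise clocks during $[-t,0]$. Let the main clocks run from time $\lfloor-t\rfloor$; this does not change the initial state. Outside $[\lfloor-t\rfloor,0]$, make $M$ sweeps per unit of time. These produce no faults, and $\mathcal D$ corresponds to the interval $[0,L]$.

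The proof of Lemma \ref{lem:cover} applies on $(\Z/L\Z)^3\times\Z$. Use it with $4K$, and choose $M$ and $\varepsilon$ accordingly. By \eqref{pj}, all islands have radius at most $c_0L$, except on an event of probability at most $C(1+t)e^{-cL^\gamma}$. Fix clocks outside this event.

Lift the clocks and islands periodically to $\Z^3$. A path of length at most $L/2$ meets at most one lift of each ball $4KI$, so it satisfies \eqref{sparse} with $4K$. A longer path $\pi$ can be cut into at most $4|\pi|/L$ such pieces, each of which accounts for a total radius of at most $L/(4K)$. So the lifted family is $K$-sparse. By Step 3 of Lemma \ref{lem:cover}, its clusters have diameter at most $Kc_0L\le L/64$. Every island contains a fault, so all clusters end before time $L$.

\textbf{Step 3} (exact recovery). Take one Kraus operator of each channel in the composition. Expand those of the $\mathcal E_x$ in products of a Pauli operator and a matrix unit of the registers. Apply one term of the resulting sum to a code vector tensored with $\sigma^*$. At every moment the vector has definite syndromes and register contents, which do not depend on the code vector. If the term is nonzero, these follow, for each kind of charge, a trajectory of our system with conservative changes of range $R+1$ at the noise rings.

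By Proposition \ref{prop:conf}, the registers are back in $\sigma^*$ at time $L$. Each Pauli operator applied belongs to one cluster. The product of those in a given cluster changes no syndrome, so it acts as a scalar on the code space. Pauli operators commute up to sign, so the whole term acts as a scalar.

Summing the terms, every Kraus operator of the composition acts as a scalar on the code space tensored with $\sigma^*$. The composition preserves the trace, so it returns $\psi\otimes\sigma^*$ exactly. The exceptional event contributes at most twice its probability to the trace norm.
\end{proof}

\begin{remark}
The perturbation $\mathcal K$ may contain Hamiltonian terms, need not be translation invariant, and acts on the registers as well as on the qubits. The only noiseless operations are the preparation and the final decoding.
\end{remark}

\end{document}
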